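\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{The}{Theorem}
\newtheorem{Pro}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{Def}{Definition}
\newtheorem{Rem}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\n}{\mathbf{n}}

\begin{document}

\title[Constrained Willmore tori and minimizers above $8\pi$]{Embedded constrained Willmore tori and minimizers with energy above $8\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every conformal class of tori contains an embedded constrained Willmore Hopf torus, and infinitely many unless it is rectangular. We prove this and then study realizations of least energy. In any genus, the infimum of the Willmore energy in a conformal class is attained by a smooth immersion into $S^3$ if it is below $12\pi$, and this constant is optimal. For the torus $\C/(\Z+(a+ib)\Z)$ with $0\le a\le\frac12$ the infimum equals $8\pi+2\pi^2a(2-a)/b+o(1/b)$ as $b\to\infty$. Hence it can exceed $8\pi$, and minimizing tori exist in all classes outside a compact part of the moduli space.
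\end{abstract}

\maketitle

\section{Introduction}
A conformal immersion $f$ of a compact Riemann surface $\Sigma$ into $S^3$ has Willmore energy $\W(f)=\int(H^2+1)dA$. Critical points of $\W$ within the conformal class are the constrained Willmore surfaces. We write $\M(\Sigma)$ for the infimum of $\W$ over the smooth conformal immersions of $\Sigma$. Up to orientation, every torus is of the form
\begin{equation}\label{moduli}
\C/(\Z+(a+ib)\Z),\qquad 0\le a\le\tfrac12,\quad b>0,\quad a^2+b^2\ge1,
\end{equation}
and we then write $\M(a,b)$. The rectangular classes are those with $a=0$.

Heller \cite{H} proved that each class \eqref{moduli} contains an immersed constrained Willmore torus. Her examples are Hopf tori in the sense of Pinkall \cite{P}, and they are not claimed to be embedded or to attain $\M$. Minimizers are known to exist if $\M(\Sigma)<8\pi$, by Kuwert and Sch\"atzle \cite{KS}, Kuwert and Li \cite{KL} and Rivi\`ere \cite{R}. For tori, Lamm and Sch\"atzle \cite{LS} extended this to $\M\le8\pi$. The bound $\M<8\pi$ holds in the rectangular classes, and \cite{H} records the open question whether it holds in all classes. For tori in $S^4$ the infimum never exceeds $8\pi$ \cite{LS}. In $S^3$, experiments reported by Heller and Pedit \cite{HP} point to a negative answer. They also led to the conjecture that the minimizers are $(1,2)$-equivariant, which Heller and Ndiaye \cite{HN} proved for certain classes near the square one.

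We first strengthen the theorem of \cite{H}: every class \eqref{moduli} contains an \emph{embedded} constrained Willmore Hopf torus, and infinitely many if $a\ne0$ (Corollary \ref{embedded}). Next we show that a smooth minimizer exists whenever $\M(\Sigma)<12\pi$ (Theorem \ref{exist}). This is optimal, since in every large genus there is a Riemann surface with $\M=12\pi$ and no minimizer (Theorem \ref{nonexist}). Finally we prove
$$\M(a,b)=8\pi+\frac{2\pi^2a(2-a)}{b}+o\Big(\frac1b\Big)\qquad(b\to\infty),$$
uniformly in $a$ (Theorem \ref{asym}). This answers the $8\pi$ question for tori in the negative. It also gives minimizers for all $b\ge b_0$. For $a\ne0$ these are not equivariant, so the conjecture of \cite{HP} fails in these classes (Corollary \ref{long}). We do not compute $b_0$, and we do not decide whether every torus has a minimizer. The undecided classes are those with $\M\ge12\pi$, which lie in a compact set.

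Several ingredients come from earlier work. The parity of branch points behind Theorem \ref{exist} was observed for smooth convergence by Laurain and Rivi\`ere \cite[Lemma C.1]{LR}; we combine it with the analysis of \cite{KL,KS}. Theorem \ref{nonexist} uses the eigenvalue method of Li and Yau \cite{LY} and the idea, used in $\R^4$ in \cite{LS}, of smoothing a branched cover and then correcting its conformal class. Scharrer, Schlierf and West \cite{SSW} showed that degenerating tori with energy tending to $8\pi$ develop two catenoidal necks. We reprove the part of this that we need. The new point in Theorem \ref{asym} is that the twist $2\pi a$ is the holonomy of a loop traced by the normal between the necks, so that the isoperimetric inequality on $S^2$ determines its cost.

\section{Embedded Hopf tori in the $3$-sphere}
Let $\gamma$ be a closed curve in the unit sphere $S^2$ with length $L$, enclosed area $A$ and geodesic curvature $\kappa$. By \cite{P}, its preimage under the Hopf fibration is a flat torus with lattice generated by $2\pi$ and $(A+iL)/2$, and with energy $\pi\int(\kappa^2+1)ds$. It is embedded if and only if $\gamma$ is simple. By \cite{BPP,H} it is constrained Willmore if $\gamma$ is \emph{constrained elastic}, that is, if
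\begin{equation}\label{elastic}
\kappa_{ss}+\tfrac12\kappa^3+\mu\kappa+\lambda=0\quad\text{for some }\mu,\lambda\in\R.
\end{equation}

\begin{The}\label{curves}
Let $0<A<4\pi$ and $L>0$ be such that $\varrho:=\sqrt{A(4\pi-A)}/L$ lies in $[1/\sqrt3,1)$. For every large $n$ there is a simple closed constrained elastic curve in $S^2$ with length $L$, enclosed area $A$ and $n$-fold rotational symmetry. The energies of these curves tend to infinity with $n$.
\end{The}

\begin{proof}
Put $\ell=L/n$ and $\varepsilon=(2\pi-A)/n$, and let $[v]$ denote the matrix of $x\mapsto v\times x$. For $k\in L^2(\R/\Z)$ with $\int_0^1k=\varepsilon$, solve $F'=F[(k,0,\ell)]$ with $F(0)=\mathrm{Id}$. The first column $\gamma$ of $F$ is a spherical curve of speed $\ell$ and curvature $\kappa=k/\ell$. It satisfies $\gamma(x+1)=M\gamma(x)$, where $M=F(1)$.

Let $\vartheta(x)=\int_0^xk$ and $Z=\int_0^1e^{i\vartheta}$, and write $F=\tilde F\exp[(\vartheta,0,0)]$. Then
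\begin{equation}\label{frenet}
\tilde F'=\ell\tilde F\,[(0,-\sin\vartheta,\cos\vartheta)],\qquad \gamma'=\ell\tilde F\,(0,\cos\vartheta,\sin\vartheta)^t.
\end{equation}
So $M=\mathrm{Id}+[(\varepsilon,-\ell\operatorname{Im}Z,\ell\operatorname{Re}Z)]+O(n^{-2})$, uniformly in $k$. The rotation angle $\Theta$ of $M$ therefore satisfies
\begin{equation}\label{angle}
(n\Theta)^2=4\pi^2+L^2(|Z|^2-\varrho^2)+O(1/n).
\end{equation}

We minimize $\int_0^1k^2$ subject to $\int_0^1k=\varepsilon$ and $\Theta=2\pi/n$. For $k=\varepsilon+2\pi h\cos2\pi x$ we have $Z=J_0(h)+O(1/n)$, where $J_0$ is the Bessel function. Now $J_0(0)=1>\varrho$, while for $h=7/5$
$$0<J_0(h)\le1-h^2/4+h^4/64<0.571<\varrho .$$
By \eqref{angle} some $h\in(0,7/5)$ is admissible if $n$ is large. As $M$ is weakly continuous in $k$, a minimizer exists, and it satisfies
\begin{equation}\label{small}
\|k-\varepsilon\|_{L^2}\le\tfrac75\sqrt2\,\pi<1.98\,\pi,\qquad |Z|=\varrho+O(1/n).
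\end{equation}
Its curve closes after $n$ periods and has length $L$.

We show that $\gamma$ is simple. By \eqref{frenet} and \eqref{small}, $M$ moves every point of $\gamma$ by $\ell(\varrho+O(1/n))>\ell/2$, and the nontrivial powers of $M$ move it at least as far. Hence $\gamma(x)=\gamma(y)$ implies $|x-y|\le1/2$ modulo $n$. The periodic function $\vartheta-\varepsilon x$ has variation less than $1.98\pi$ per period, and so oscillation less than $0.99\pi$. By \eqref{frenet}, on any interval of length $1/2$ the vector $\gamma'$ then has a positive component in a fixed direction. Thus $\gamma$ is simple. Since $\int\kappa\,ds=2\pi-A$, it encloses the area $A$. It is not a circle, because $\varrho<1$.

Let $v$ be the unit axis of $M$. We have $\delta M=\big(\int_0^1\delta k\,[\gamma]\big)M$, so the gradient of $\operatorname{tr}M$ is a nonzero multiple of $\langle\gamma,v\rangle$. This function is not constant. Hence the two constraints are independent, and $\kappa=c_1+c_2\langle\gamma,v\rangle$ with constants $c_1,c_2$. Both sides are periodic, so this holds on $\R$, and $\gamma$ is smooth by bootstrapping. For $y=c_2\langle\gamma\times\gamma_s,v\rangle$ the Frenet equations give
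$$y_s=-\kappa\kappa_s,\qquad \kappa_{ss}=c_1-\kappa+\kappa y.$$
This yields \eqref{elastic}. Finally $\|k\|_{L^2}\ge1-|Z|$ stays away from zero, and $\int\kappa^2ds=n^2L^{-1}\|k\|^2_{L^2}$.
\end{proof}

\begin{Cor}\label{embedded}
Every conformal class of tori contains an embedded constrained Willmore Hopf torus. Every non-rectangular class contains infinitely many, no two of them M\"obius equivalent.
\end{Cor}

\begin{proof}
Given $(a,b)$ as in \eqref{moduli}, put $A+iL=4\pi/(1-a-ib)$. Then $(A+iL)/4\pi$ is equivalent to $a+ib$ under $SL(2,\Z)$. Since $b^2\ge3/4$,
$$\frac{A(4\pi-A)}{L^2}=(1-a)\Big(1-\frac{a(1-a)}{b^2}\Big)\in\big[\tfrac13,1\big].$$
The value $1$ occurs only for $a=0$, and then we take a circle. Otherwise Theorem \ref{curves} applies.
\end{proof}

\begin{Rem}
The rectangular classes are true exceptions. For a simple curve other than a circle, $(A+iL)/4\pi$ lies in the open ideal triangle with vertices $0,1,\infty$. This triangle meets no $SL(2,\Z)$-translate of the imaginary axis.
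\end{Rem}

\section{Minimizers in a Fixed Conformal Class}
We pass to $\R^3$ by stereographic projection. There $\W=\int H^2dA$, the form $(H^2-K)dA$ is M\"obius invariant, and the Gauss map $\n$ satisfies $|d\n|^2=2H^2+2(H^2-K)\ge2|K|$.

\begin{Def}
A \emph{weak immersion} of a Riemann surface is a $W^{2,2}_{loc}$ map to $\R^3$ whose induced metric is locally $e^{2u}|dz|^2$ with $u\in L^\infty_{loc}$. Weak immersions \emph{converge weakly} if they do so in $W^{2,2}_{loc}$ with locally uniformly bounded $u$.
\end{Def}

The integrals of $H^2$ and $H^2-K$ are lower semicontinuous under this convergence. We use the following known results, with the numbering of the arXiv version of \cite{KL}.

\begin{Pro}[\cite{KL,KS}]\label{known}
Let $\Sigma$ be a compact Riemann surface and $D$ the unit disc.
\begin{enumerate}
\item[(a)] For a weak immersion of $D\setminus\{0\}$ with finite area and finite $\int|d\n|^2$, there is an integer $m\ge0$, the order at $0$, such that $u-m\log|z|$ is continuous at $0$. Call a map $f$ of $\Sigma$ with finitely many such singularities a branched immersion. Its inversion at any $x_0\in\R^3$ has
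$$\int H^2dA=\W(f)-4\pi\sum_{f(p)=x_0}(m(p)+1)$$
\cite[Theorem 3.1 and (3.1)]{KL}. In particular $\W(f)\ge4\pi(m(p)+1)$ for all $p$.
\item[(b)] A sequence of weak immersions of $\Sigma$ with bounded energy has a subsequence which, after M\"obius transformations, converges weakly off a finite set to a branched immersion \cite[Proposition 4.1 and its proof]{KL}.
\item[(c)] A sequence of closed surfaces with bounded energy has a subsequence which avoids a fixed ball \cite[proof of Proposition 4.1]{KL}. The area of a closed surface is at most $\W\cdot\operatorname{diam}^2$ \cite[Section 2.2]{KL}.
\item[(d)] If $\int_D|d\n|^2\le4\pi$, then $\|u\|_{L^\infty(D_{1/2})}+\|\nabla u\|_{L^2(D_{1/2})}\le C(1+\|u\|_{L^1(D)})$ \cite[Corollary 2.5]{KL}.
\item[(e)] A minimizer of $\W$ among the weak immersions of $\Sigma$ is smooth and constrained Willmore \cite{KS}. No energy bound is needed here; see also \cite[Section 1]{LS}.
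\end{enumerate}
\end{Pro}

\subsection{Existence below $12\pi$}
The next lemma is a version of \cite[Lemma C.1]{LR} for weak convergence.

\begin{Lem}\label{parity}
Let weak immersions $f_k$ of $D$ converge weakly on $D\setminus\{0\}$ to a map $f$ as in Proposition \ref{known}(a). Then the order $m$ of $f$ at $0$ is even.
\end{Lem}

\begin{proof}
The open set $V$ of $3\times2$ matrices of rank two retracts to $SO(3)$. Call a map $g$ on an annulus about $0$ \emph{null} if, for almost every $\rho$, the restriction of $dg$ to $|z|=\rho$ is a contractible loop in $V$. If null maps $g_k$ converge weakly in $W^{2,2}_{loc}$ to a weak immersion $g$, then $g$ is null. Indeed, by Rellich's theorem and Fatou's lemma, on almost every circle a subsequence of $dg_k$ converges to $dg$ in $L^2$ and is bounded in $W^{1,2}$, so it converges uniformly.

Smooth immersions of a disc are null. The mollifications of a weak immersion are immersions \cite[Section 2]{KL}, so each $f_k$ is null. Hence $f$ is null, and so are the maps $r^{-m-1}(f(rz)-f(0))$ on $1<|z|<2$. As $r\to0$, their conformal factors converge uniformly to a positive multiple of $|z|^m$, and $\int|d\n|^2\to0$. A subsequence therefore converges weakly to a conformal harmonic map into a plane with this conformal factor. Up to a similarity the limit is $z^{m+1}$. Its differential makes $m$ full turns along a circle, and such a loop is contractible in $SO(3)$ only for even $m$.
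\end{proof}

\begin{The}\label{exist}
If $\M(\Sigma)<12\pi$, then $\M(\Sigma)$ is attained by a smooth constrained Willmore immersion.
\end{The}

\begin{proof}
Apply Proposition \ref{known}(b) to a minimizing sequence among the weak immersions of $\Sigma$. The limit has energy below $12\pi$, so by (a) all its orders are at most $1$. By Lemma \ref{parity} they vanish. Thus the limit is a minimizing weak immersion, and (e) applies.
\end{proof}

\subsection{Riemann surfaces without a minimizer}
\begin{Pro}\label{triple}
Let $\Sigma$ have positive genus and admit a holomorphic map $P:\Sigma\to\C P^1$ of degree $3$ whose ramification points all have multiplicity $3$. Then $\M(\Sigma)\le12\pi$.
\end{Pro}

\begin{proof}
Assume that $\infty$ is a regular value, and view $P$ as a map to $\C\times\{0\}\subset\R^3$ with three flat ends. By Proposition \ref{known}(a), an immersion that agrees with $P$ near the ends defines a closed surface in $S^3$ of energy $12\pi+\int H^2dA$.

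Near each ramification point write $P=w_0+z^3/3$, and replace $P$ by
$$\big(w_0+z^3/3-\chi\varepsilon^2\bar z,\ \chi\varepsilon\operatorname{Re}z^2\big),$$
where $\chi$ is a fixed cutoff function equal to $1$ near $0$. Where $\chi=1$, this is a conformal parametrization of Enneper's minimal surface. For small $\varepsilon>0$ we obtain an immersion with $\int H^2dA=O(\varepsilon^2)$ and with Beltrami coefficient $O(\varepsilon)$ in $L^\infty$.

It remains to correct the conformal class. The projection $\Pi$ from Beltrami coefficients to Teichm\"uller space is smooth for the $L^\infty$ norm. Its derivative at $0$ sends $\mu$ to the functional $q\mapsto\int\mu q$ on holomorphic quadratic differentials \cite{IT}. Choose points $p_1,\dots,p_d$, away from the poles and the cutoff regions, such that $q\mapsto(q(p_j))$ is an isomorphism onto $\C^d$. Here we use the coordinate $w=P-P(p_j)$ near $p_j$. Fix an even real function $\phi\in C_c^\infty(D)$ with $\int\phi_{\bar w}^2=1$; a suitable elongated bump will do. For small $\xi\in\C^d$ and $r>0$, replace the plane near $p_j$ by the graph of
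$$h_j=|\xi_j|^{1/2}\,r\,\phi\big(e^{-i\arg(\xi_j)/2}w/r\big).$$
This depends continuously on $\xi$ and adds $O(|\xi|)$ to the energy. The Beltrami coefficient $\mu_\xi$ of these graphs is $(\partial_{\bar w}h_j)^2+O(|\xi|^2)$, so
$$\int\mu_\xi q=r^2\sum_j\xi_j\big(q(p_j)+O(r)\big)+O(|\xi|^2).$$
Fix $r$ small. For all small $\delta$, the map $\xi\mapsto\Pi(\mu_\xi)$ on $|\xi|\le\delta$ then has nonzero degree over $\Pi(0)$. This persists when the Enneper pieces are inserted with $\varepsilon$ small enough. We obtain immersions in the class of $\Sigma$ with energy $12\pi+O(\delta)$.
\end{proof}

\begin{The}\label{nonexist}
In every sufficiently large genus there is a Riemann surface $\Sigma$ with $\M(\Sigma)=12\pi$ such that every conformal immersion of $\Sigma$ into $S^3$ has $\W>12\pi$.
\end{The}

\begin{proof}
Take a maximal $\delta$-separated set in $S^2=\C P^1$. The discs $B_{\delta/2}$ about its points are disjoint, and the discs $B_\delta$ cover $S^2$ with bounded overlap. Add any number of points outside the discs $B_{\delta/2}$, to obtain $w_1,\dots,w_N\ne\infty$. Choose $m_j\in\{1,2\}$ with $3\mid\sum m_j$. The cyclic cover $P:\Sigma\to S^2$ given by $y^3=\prod(w-w_j)^{m_j}$ has genus $N-2$, and $\M(\Sigma)\le12\pi$ by Proposition \ref{triple}. We give $\Sigma$ the pulled back metric, which has area $12\pi$.

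Let $\phi$ be a smooth function on $\Sigma$ whose average over the deck group is zero. The preimage of a concentric circle in a disc $B_{\delta/2}$ is a single circle of length at most $3\pi\delta$, on which $\phi$ has mean zero. Hence $\int\phi^2\le\frac94\delta^2\int|d\phi|^2$ over $P^{-1}(B_{\delta/2})$. Apply the Poincar\'e inequality
$$\int_{B_\delta}\psi^2\le C\int_{B_{\delta/2}}\psi^2+C\delta^2\int_{B_\delta}|d\psi|^2$$
to $\psi(w)=\big(\sum_{P(p)=w}\phi(p)^2\big)^{1/2}$ and sum over the discs. This gives $\int_\Sigma\phi^2\le C\delta^2\int_\Sigma|d\phi|^2$ with an absolute constant. We fix $\delta$ with $C\delta^2\le1/3$.

Now let $f:\Sigma\to S^3\subset\R^4$ be a conformal immersion. After a M\"obius transformation $\int_\Sigma f=0$, see \cite{LY}. Write $f=f_0+f_1$, where $f_0$ is the average over the deck group. This splitting is orthogonal in $L^2$ and for the Dirichlet integral. As $f_0$ descends to a map of mean zero on $S^2$,
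$$2\W(f)\ge2\operatorname{Area}(f)=\int|df|^2\ge2\int|f_0|^2+3\int|f_1|^2=24\pi+\int|f_1|^2.$$
An invariant map is singular at the ramification points, so $f_1\ne0$.
\end{proof}

\begin{Rem}
Proposition \ref{triple} also applies to the hexagonal torus. So this torus either has a minimizer or has $\M=12\pi$.
\end{Rem}

\section{Conformal Type and Willmore Energy of Long Tori}
\begin{The}\label{asym}
As $b\to\infty$ we have, uniformly in $a\in[0,\frac12]$,
$$\M(a,b)=8\pi+\frac{2\pi^2a(2-a)}{b}+o\Big(\frac1b\Big).$$
\end{The}

Put $T=2\pi b$ and $\alpha=2\pi a$, so that the second term is $\pi\alpha(4\pi-\alpha)/T$. We regard an immersion of the torus as a map on the cylinder $\mathcal C=\R\times\R/2\pi\Z$ with
\begin{equation}\label{period}
f(t+T,\theta+\alpha)=f(t,\theta).
\end{equation}
We write $\oint$ for integration in $\theta$, $\|\cdot\|$ for the $L^2(d\theta)$ norm, and a bar over a real quantity for its mean in $\theta$. The symbol $\iint_I$ denotes integration over $t\in I$ and all $\theta$ with respect to $dt\,d\theta$. Further, $R_\theta$ is the rotation about the third axis, and
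$$c(t,\theta)=(\cosh t\cos\theta,\ \cosh t\sin\theta,\ t)$$
is the catenoid.

\subsection{Holonomy}
\begin{Def}
A path $G=(G_1,G_2,N)$ in $SO(3)$ is \emph{horizontal} if $G_1$ and $G_2$ are parallel along the spherical curve $N$. Its \emph{length} is the length of $N$.
\end{Def}

We need the following form of the classical isoperimetric inequality.

\begin{Lem}\label{iso}
A horizontal path from $G$ to $GR_\beta$ has length at least $\varphi(\beta):=\sqrt{d(4\pi-d)}$, where $d=\dist(\beta,2\pi\Z)$.
\end{Lem}

\begin{proof}
By approximation we may assume that $N$ is a geodesic polygon in general position. Split it into simple loops. A simple loop enclosing the area $A$ has holonomy $\pm A$ and length at least $\sqrt{A(4\pi-A)}\ge\varphi(A)$. The holonomies add modulo $2\pi$. Since $\varphi$ is a concave increasing function of $d$ which vanishes at $0$, it is subadditive.
\end{proof}

For a smooth conformal immersion with \eqref{period} put
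$$e^u=|f_t|,\quad e_1=e^{-u}f_t,\quad e_2=e^{-u}f_\theta,\quad \n=e_1\times e_2,\quad U=He^u,\quad \nu=\bar u'.$$
The structure equations give $-\Delta u=Ke^{2u}$ and
\begin{equation}\label{structure}
\langle\partial_te_1,e_2\rangle=-u_\theta,\qquad\langle\partial_\theta e_1,e_2\rangle=u_t,\qquad \n_t=\n\times\n_\theta-2Ue_1.
\end{equation}
The quantity $\E(I)=\iint_I(H^2-K)e^{2u}$ is M\"obius invariant, and it equals $\W(f)$ if $I$ is a period. For the catenoid $\E(\R)=4\pi$.

\begin{Lem}
For every interval $I=[t_1,t_2]$ and every $t$,
\begin{gather}
2\pi\big(\nu(t_2)-\nu(t_1)\big)=-\iint_IKe^{2u}=\E(I)-\iint_IU^2,\label{GB}\\
\dist(\nu(t),\Z)\le\|\n_\theta(t,\cdot)\|^2,\label{integer}\\
\iint_I|\nabla(u-\bar u)|\le C\iint_\R e^{-\dist(t,I)}|\nabla\n|^2.\label{green}
\end{gather}
Moreover $|\nu|\le\W(f)$.
\end{Lem}

\begin{proof}
Integrating $-\Delta u=Ke^{2u}$ gives \eqref{GB}. The bound on $\nu$ follows, because $\nu$ has a zero and $\int|K|dA\le2\W$. By \eqref{structure}, the spherical loop $\n(t,\cdot)$ has holonomy $-2\pi\nu(t)$. So \eqref{integer} follows from Lemma \ref{iso} and the Cauchy--Schwarz inequality. Finally, $u-\bar u$ is the convolution of $Ke^{2u}$ with $-\frac1{2\pi}\log|1-e^{-|t|+i\theta}|$, since the difference is bounded, harmonic and of mean zero. The gradient of this kernel is integrable and decays like $e^{-|t|}$, which gives \eqref{green}.
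\end{proof}

\subsection{The upper bound}
\begin{Pro}\label{upper}
$\M(a,b)\le8\pi+\pi\alpha(4\pi-\alpha)/T+O(T^{-2})$, uniformly in $a$.
\end{Pro}

\begin{proof}
We let $T$ be large, allow all $|\alpha|\le\pi+1$, and put $\Lambda^2=|\alpha|(4\pi-|\alpha|)$. Let $N$ run with constant speed and period $T$ through a circle of length $\Lambda$. For the appropriate orientation, a horizontal lift satisfies $G(t+T)=G(t)R_{-\alpha}$. We have $G'=G[\Omega]$ with $\Omega=(\Omega_1,\Omega_2,0)$, $|\Omega|=\Lambda/T$ and $|\Omega'|=O(T^{-2})$. We choose $G$ continuous in $(T,\alpha)$.

With a fixed cutoff function, change $c$ to a map $\tilde c$ which equals $c$ for $|t|\le T/4-2$ and equals $c_0=\frac12e^{|t|}(\cos\theta,\sin\theta,0)$ for $|t|\ge T/4-1$. Define
$$f(t,\theta)=\begin{cases}G(t)\,\tilde c(t,\theta),&|t|\le T/4,\\[1mm]
\frac14e^{T/2}\,G(t)\,\dfrac{\tilde c}{|\tilde c|^2}(t-T/2,\theta),&|t-T/2|\le T/4.\end{cases}$$
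The two pieces fit together smoothly, and $f$ extends smoothly by \eqref{period}. The second piece is the inversion of a piece of the first kind, so it suffices to estimate the first.

Let $w=\Omega_1\sin\theta-\Omega_2\cos\theta$. By direct computation the surface $Gc_0$ has the metric
\begin{equation}\label{model}
|c_0|^2\big((1+w^2)dt^2+d\theta^2\big),\qquad\text{and}\qquad|H|\,|c_0|=|w|+O(T^{-2}).
\end{equation}
For $Gc$, the metric divided by $\cosh^2t$ and the function $H\cosh t$ depend smoothly on $\Omega$, $\Omega'$ and the $2$-jet of $c$ divided by $\cosh t$. This jet is bounded and uniformly nondegenerate. It differs from the normalized jet of $c_0$ by $O(\delta(t))$, where $\delta(t)=(1+|t|)e^{-|t|}$. For $\Omega=\Omega'=0$ the surface is conformal and minimal. The cutoff changes the jet only by $O(Te^{-T/4})$. Taylor's formula in $(\Omega,\Omega')$ thus shows that $f$ is immersed, that its metric is $\cosh^2t\,(dt^2+d\theta^2+O(\delta/T+T^{-2}))$, and that
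$$|H|\cosh t=|w|+O(\delta/T+T^{-2}).$$
Since $\oint w^2=\pi\Lambda^2/T^2$, the piece has $\int H^2dA=\pi\Lambda^2/(2T)+O(T^{-2})$. By \eqref{model} and the Gauss--Bonnet theorem it has $-\int KdA=4\pi+O(T^{-2})$. Adding the invariant integrals of $H^2-K$ over both pieces gives
$$\W(f)=8\pi+\pi\Lambda^2/T+O(T^{-2}).$$

It remains to adjust the conformal class. The Beltrami coefficient $\mu$ of $f$ with respect to $z=t+i\theta$ is $O(1/T)$ in both $L^\infty$ and $L^1$ of the torus. Let $\eta=p\,(dz+\mu\,d\bar z)$ be the holomorphic form of the induced structure with period $2\pi i$ on the $\theta$-circles. Let $T'+i\alpha'$ be its period on the cycle given by \eqref{period}. The closed form $\beta=\eta-dz$ has no period on the $\theta$-circles, so $\int\beta\wedge\bar\beta=0$. This says $\|p-1\|_{L^2}=\|p\mu\|_{L^2}$, whence $\|p-1\|_{L^2}\le2\|\mu\|_{L^2}$. By the bilinear relation,
$$2\pi\,|T'-T+i(\alpha'-\alpha)|=\Big|\int\eta\wedge dz\Big|\le2\int|p\mu|=O(1/T).$$
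Also $(T',\alpha')$ is continuous in $(T,\alpha)$. By Brouwer's fixed point theorem, each $(T_0,\alpha_0)$ with $T_0$ large and $0\le\alpha_0\le\pi$ is attained at parameters within $O(1/T_0)$ of it. As $\Lambda^2$ is Lipschitz in $\alpha$, the claim follows.
\end{proof}

\subsection{Necks}
Following \cite{KL}, we rescale at a shortest curve.

\begin{Lem}\label{neck}
Let $f_k$ be conformal immersions of tori with $T_k\to\infty$ and $\limsup\W(f_k)\le8\pi$. Let $t_k$ minimize the length of $f_k(t,\cdot)$. Then the following holds for a subsequence.
\begin{enumerate}
\item[(i)] There is a neck at $t_k$. This means that, after translations and dilations, $f_k(t_k+t,\theta)$ converges weakly off a finite set to $Q\,c(t-t_*,\theta)$ for some $Q\in O(3)$ and $t_*\in\R$.
\item[(ii)] There are inversions $\hat f_k$ of $f_k$, centred off the surface, such that the integral of $\hat U_k^2$ over $t_k+r_k\le t\le t_k+T_k-r_k$ tends to $0$ whenever $r_k\to\infty$. If $\hat t_k$ minimizes the length of $\hat f_k(t,\cdot)$, then $\dist(\hat t_k-t_k,T_k\Z)\to\infty$.
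\end{enumerate}
\end{Lem}

\begin{proof}
Normalize $t_k=0$ and $\bar u_k(0)=0$. By \eqref{green} and the bound on $\nu$, the $u_k$ are bounded in $W^{1,1}_{loc}(\mathcal C)$. Let $S$ be the finite set of atoms of mass at least $4\pi$ of a limit of the measures $|\nabla\n_k|^2dt\,d\theta$. By Proposition \ref{known}(d) and $\Delta f_k=2U_ke^{u_k}\n_k$, translates of $f_k$ converge weakly on $\mathcal C\setminus S$ to a weak immersion $f$. The functions $u_k$ are bounded below on an arc of $\{t=0\}$. By the choice of $t_k$, the lengths of the curves $f(t,\cdot)$ for large $|t|$ therefore stay away from zero.

Let $\iota$ be the inversion in a ball avoided by all $f_k$, and put $\hat f_k=\iota\circ f_k$. By Proposition \ref{known}(c) and (a), $\hat f=\iota\circ f$ is a branched immersion of the sphere $\mathcal C\cup\{\pm\infty\}$ with $\W(\hat f)\le8\pi$. It maps both $\pm\infty$ to $\iota(\infty)$, since otherwise the lengths of $f(t,\cdot)$ would tend to zero. The formula in (a) now shows that $\W(\hat f)=8\pi$ and that $f$ is minimal. It also shows that $\pm\infty$ have order zero and are the only preimages of $\iota(\infty)$. The points of $S$ have order zero by (a) and Lemma \ref{parity}. So $f$ is a complete minimal immersion of $\mathcal C$ with $u=|t|+O(1)$. It has total curvature $-4\pi$ and is therefore a catenoid \cite{O}. This proves (i).

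The first claim in (ii) follows from $\W(\hat f)=8\pi$ and lower semicontinuity. For the second, the lengths of $\hat f(t,\cdot)$ tend to zero as $t\to\infty$, while those of $\hat f_k(t,\cdot)$ stay away from zero for bounded $t$.
\end{proof}

\subsection{The lower bound}
\begin{proof}[Proof of Theorem \ref{asym}]
If the theorem fails, then by Proposition \ref{upper} there are $\varepsilon>0$ and a sequence of conformal immersions with $T\to\infty$ and
\begin{equation}\label{contra}
T(\W-8\pi)\le\pi\alpha(4\pi-\alpha)-\varepsilon.
\end{equation}
We omit the index and pass to subsequences freely.

\emph{Step 1: two M\"obius positions.}
Apply Lemma \ref{neck} three times: to the given sequence, to the resulting inversion $f^1$, and to the resulting inversion $f^0$ of $f^1$. By (ii), the second neck is far from the first and from the third. Each neck contributes at least $4\pi-o(1)$ to $\E$, and the total is at most $8\pi+o(1)$. So the first and third necks are at bounded distance modulo $T$. After similarities and a shift of $t$, we have $f^1=f^0/|f^0|^2$, a neck of $f^0$ at $0$, and a neck of $f^1$ at some $s\in(0,T)$ with $s\to\infty$ and $T-s\to\infty$. Put
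$$J_+=[r,s-r],\qquad J_-=[s+r,T-r].$$
For any choice of $r\to\infty$ we have $\E(J_\pm)\to0$, since the necks exhaust the energy. By (ii), also $\iint_{J_\pm}U^2\to0$ for both $f^0$ and $f^1$. Use this with $r/2$ in place of $r$ and apply \eqref{green}. For both immersions we get
\begin{equation}\label{flat}
\iint_{J_\pm}\big(|\nabla\n|^2+|\nabla(u-\bar u)|\big)\to0.
\end{equation}
By \eqref{GB}, the oscillation of $\nu$ on $J_\pm$ tends to zero. The catenoid has $\nu=\tanh t$. So if $r=o(T)$ tends to infinity slowly enough, then
\begin{equation}\label{signs}
\nu^0\to\pm1,\qquad\nu^1\to\mp1\qquad\text{uniformly on }J_\pm .
\end{equation}
As $\nu^0$ is bounded and has mean zero over a period, both intervals have length at least $T/3$.

Let $\sigma=\pm1$ denote the limit in \eqref{signs} for the immersion and the interval at hand. Put $\Phi=(\sigma e_1,e_2,\sigma\n)\in SO(3)$. We write $\Phi(t)\approx G$ if $\oint|\Phi(t,\theta)-GR_\theta|\to0$; by boundedness the same then holds in $L^2$. For the catenoid $c$, with $\sigma=\operatorname{sign}t$, the frame $\Phi$ tends to $R_\theta$ at both ends. Under weak convergence the frames converge in $L^2$ on each fixed circle which avoids the exceptional set. So for slowly growing $r$ there are $G^0,G^1\in SO(3)$ with
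\begin{equation}\label{across}
\Phi^0(\pm r)\approx G^0,\qquad\Phi^1(s\pm r)\approx G^1.
\end{equation}

\emph{Step 2: splitting off $8\pi$.}
Choose $p\in J_+$ and $q\in J_-$ at which the $\theta$-integral of the integrand in \eqref{flat} is $o(1/T)$ for both immersions. By \eqref{integer}, at these points \eqref{signs} holds with error $o(1/T)$. Apply \eqref{GB} to $f^0$ on $[q-T,p]$ and to $f^1$ on $[p,q]$. Since $\E$ is M\"obius invariant,
\begin{equation}\label{excess}
\W=8\pi+\iint_{[q-T,p]}(U^0)^2+\iint_{[p,q]}(U^1)^2+o(1/T).
\end{equation}

\emph{Step 3: the frames agree at $p$ and $q$.}
Let $X=e^{u^0}f^0/|f^0|^2$. The relation $u^1=u^0-2\log|f^0|$ and the transformation law of the mean curvature give
$$2\langle X,e_1^0\rangle=u^0_t-u^1_t,\quad 2\langle X,e_2^0\rangle=u^0_\theta-u^1_\theta,\quad 2|\langle X,\n^0\rangle|\le|U^0|+|U^1|.$$
On the circles $t=p$ and $t=q$ we thus have $X-\sigma^0e_1^0\to0$ in $L^1$, and the same holds for $X/|X|$. The differential of the inversion is a positive multiple of the reflection in $X^\perp$. Hence $e_1^1+e_1^0\to0$ and $e_2^1-e_2^0\to0$ in $L^1$. Since $\sigma^1=-\sigma^0$, we get $\oint|\Phi^0-\Phi^1|\to0$ at $p$ and $q$.

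\emph{Step 4: the frames move horizontally.}
Consider $f^0$ on $[r,p]$ and $[q,T-r]$, and $f^1$ on $[p,s-r]$ and $[s+r,q]$. We claim that on each of these intervals $I$ there is a horizontal path $G$ with $\Phi(t)\approx G(t)$ uniformly in $t$, and
\begin{equation}\label{length}
\operatorname{length}(G)\le\big(\pi^{-1/2}+o(1)\big)\int_I\|U\|\,dt+o(1).
\end{equation}
By \eqref{flat} and the trace inequality, $\|\n-\bar\n\|\to0$ uniformly on $J_\pm$, and so $|\bar\n|\to1$. The curve $N=\sigma\bar\n/|\bar\n|$ satisfies
$$\|\sigma\n-N\|\le2\|\n-\bar\n\|\le2\|\n_\theta\|,\qquad|N'|\le|\bar\n'|/|\bar\n|\le\|\n_t\|.$$
One endpoint $t_0$ of $I$ adjoins a neck. By \eqref{across} and \eqref{period}, there is a horizontal lift $G$ of $N$ with $\Phi(t_0)\approx G(t_0)$. Let $i,j\in\{1,2\}$. The vector $G_j'$ is a multiple of $N$, and the tangential part of $\partial_t\Phi_i$ has length $|u_\theta|$. Therefore
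$$|\partial_t\langle\Phi_i,G_j\rangle|\le|u_\theta|+\big(|\n_t|+|N'|\big)\,|\sigma\n-N|.$$
The integral $\iint_I$ of the right hand side tends to zero by \eqref{flat}. This proves $\Phi(t)\approx G(t)$ uniformly.

In particular $\sigma e_1=\cos\theta\,G_1+\sin\theta\,G_2+o(1)$ in $L^2(d\theta)$. Bessel's inequality gives $|\oint Ue_1|\le(\sqrt\pi+o(1))\|U\|$. By \eqref{structure},
$$|\bar\n'|=\Big|\frac1{2\pi}\oint(\n-\bar\n)\times\n_\theta-\frac1\pi\oint Ue_1\Big|\le\|\n_\theta\|^2+\big(\pi^{-1/2}+o(1)\big)\|U\|.$$
Integration over $I$ yields \eqref{length}.

\emph{Step 5: conclusion.}
Let $\Lambda$ be the total length of the four paths. By \eqref{length}, \eqref{excess} and the Cauchy--Schwarz inequality,
$$\pi\Lambda^2\le T(\W-8\pi)+o(1),$$
where we used that the right hand side is bounded by \eqref{contra}. By Step 3 and \eqref{across}, consecutive paths fit together up to $o(1)$. Up to $o(1)$, the first starts at $G^0$, and by \eqref{period} the last ends at $G^0R_{-\alpha}$. Left multiplication by a rotation preserves horizontality and length. So we can join the four paths, using rotations close to the identity, and then close up the curve $N$ by an arc of length $o(1)$. The resulting loop has holonomy $-\alpha+o(1)$. Lemma \ref{iso} gives $\Lambda^2\ge\alpha(4\pi-\alpha)-o(1)$, which contradicts \eqref{contra}.
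\end{proof}

\subsection{The minimizers}
As in \cite{H}, a torus is \emph{equivariant} if a nontrivial one-parameter group of translations of its domain is induced by a one-parameter group of M\"obius transformations.

\begin{Cor}\label{long}
There is $b_0$ such that every class \eqref{moduli} with $b\ge b_0$ contains a smooth minimizer of $\W$, and no minimizer in such a class is equivariant if $a\ne0$. For every $a_0>0$ we have $\M(a,b)>8\pi$ whenever $a\ge a_0$ and $b$ is sufficiently large.
\end{Cor}

\begin{proof}
Existence and the last claim follow from Theorems \ref{exist} and \ref{asym}. Suppose that $f_k$ are equivariant minimizers with $b_k\to\infty$. By Lemma \ref{neck} we may assume that they converge to a catenoid near $t=0$. The translations preserve the density $(H^2-K)e^{2u}$. If they changed $t$, we would have $\E(I)=|I|\,\W/T\to0$ for bounded $I$, which is impossible at a neck. So $\partial_\theta f_k=Y_k\circ f_k$ for conformal vector fields $Y_k\in\mathfrak{so}(4,1)$.

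A nonzero conformal field cannot vanish on a piece of surface. Hence the $Y_k$ are bounded and converge to the rotation field of the catenoid. The map $\exp(2\pi Y_k)$ fixes the torus pointwise and is thus the identity. So $Y_k$ is conjugate into $\mathfrak{so}(4)$ and has eigenvalues in $i\Z$. For large $k$ these are the eigenvalues of the limit. After a M\"obius transformation we therefore have $f_k(t,\theta)=R_\theta f_k(t,0)$. Being immersed, $f_k$ avoids the axis. By conformality its azimuth is $\theta$ plus a constant, and \eqref{period} gives $a_k=0$.
\end{proof}

\end{document}
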